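\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Degenerate singular Yamabe metrics]{Degenerate solutions of the Yamabe problem with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complete conformal metrics of scalar curvature $n(n-1)$ on a sphere with $k$ punctures form a moduli space. Mazzeo, Pollack and Uhlenbeck proved that it is locally a real analytic set, smooth wherever the Jacobi operator has no $L^2$ kernel, and asked whether singular points ever occur. We show that they do. In every large dimension and for every large $k$, there are punctures for which a degenerate metric exists and the moduli space is not even a topological manifold. The proof first finds a degenerate solution of the Yamabe equation with a positive source on two hyperplanes. The source is then replaced by many half bubble towers, whose parameters solve infinite systems of Toda type.
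\end{abstract}

\maketitle
\centerline{AMS subject classification: 35J61, 53C18, 58D27}

\section{Introduction}

This paper is about the space of positive solutions of
\begin{equation}\label{main}
-\Delta u=c_nu^\beta\quad\text{in }\R^n\setminus\Sigma,
\end{equation}
where $n\ge3$, $\Sigma=\{p_1,\dots,p_k\}$, and
$$a=\frac{n-2}2,\qquad \beta=\frac{n+2}{n-2},\qquad c_n=n(n-2).$$

Geometrically, \eqref{main} says that $g_u=4u^{2/a}|dx|^2$ has scalar curvature $n(n-1)$. Identify $\R^n\cup\{\infty\}$ with $\Sn$. The \emph{moduli space} $\M_\Sigma$ consists of the solutions for which $g_u$ is a smooth complete metric on $\Sn\setminus\Sigma$. It carries the topology of smooth convergence on compact subsets of $\Sn\setminus\Sigma$. A \emph{Jacobi field} of $u$ is a solution of $-\Delta J=c_n\beta u^{\beta-1}J$ with $J/u$ smooth on $\Sn\setminus\Sigma$; equivalently, $(\Delta_{g_u}+n)(J/u)=0$. One calls $u$ \emph{degenerate} if it has a Jacobi field $J\ne0$ with $J/u\in L^2(g_u)$.

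Schoen \cite{S} proved that $\M_\Sigma\neq\emptyset$ for $k\ge2$. By \cite{CGS,KMPS}, every end of every solution is asymptotic to a Delaunay metric. Mazzeo, Pollack and Uhlenbeck \cite{MPU} showed that $\M_\Sigma$ is locally a real analytic set, and that it is a $k$-dimensional manifold near each nondegenerate point. In their concluding section they raised the problem of whether singular points, or degenerate solutions, exist at all.

Nondegenerate solutions have since been produced by several gluing constructions \cite{MPU2,MP,R}. For the parallel theory of constant mean curvature surfaces, nondegeneracy is known for all coplanar $k$-unduloids \cite{GKKRS}. The recent papers \cite{CM,LZ} address existence, for other backgrounds and other singular sets. Bifurcation is known when the singular set is a circle \cite{BPS}. For finite $\Sigma$, as far as we know, no degenerate solution has been found.

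Our result answers the question.

\begin{teo}\label{thm}
There is $n_0$, and for each $n\ge n_0$ there is $k_0(n)$, with the following property. For every $k\ge k_0(n)$ there is a set $\Sigma\subset\R^n$ of $k$ points such that
\begin{itemize}
\item[(a)] $\M_\Sigma$ contains a degenerate solution;
\item[(b)] $\M_\Sigma$ is not a topological manifold.
\end{itemize}
\end{teo}

The proof does not give an explicit $n_0$, and the question remains open in low dimensions. The size of $n$ matters only in Proposition \ref{wall}; the rest works for $n\ge7$.

The main tool comes from the work of Ao, DelaTorre, Gonz\'alez and Wei \cite{ADGW} on the fractional Yamabe problem, which in turn builds on \cite{K,Ma}. They replace a Delaunay end by a half tower of bubbles, let each bubble move separately, and reduce the equation to an infinite system of Toda type. Seen from outside, such a tower is a point charge. In \cite{ADGW} a fixed number of these charges balance one another. Here their number is very large, so that together they act as a source of order one, spread over two orthogonal hyperplanes. The passage from many small singularities to a distributed term is familiar from homogenization \cite{CiM}, and estimates independent of the number of bubbles appear in \cite{LWX}.

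Three further ingredients are needed. The first is a degenerate solution of the equation with such a source. On the round sphere, a small source at $x$ shifts the eigenvalue of the Jacobi field $x_1$ by a positive multiple of $1-\frac n2x_1^2$. In high dimensions this has both signs on a sphere orthogonal to $\{x_1=0\}$, and we use this to make an eigenvalue cross zero. The second is that the towers are almost invisible to perturbations which are odd across the hyperplanes. The crossing therefore survives the gluing and produces a symmetry breaking bifurcation. The third is Smith theory, which shows that such a bifurcation cannot take place in a manifold.

\medskip

Section \ref{s2} recalls some facts on Delaunay ends and solves the problem with a source. Section \ref{s3} constructs the towers, Section \ref{s4} derives their Toda system, and Section \ref{s5} studies their response to odd perturbations. Theorem \ref{thm} is proved in Section \ref{s6}. The Appendix contains a compactness lemma.

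\section{Delaunay ends and wall solutions}\label{s2}

Let $w(x)=(1+|x|^2)^{-a}$ be the standard bubble, and put
$$A=\int_{\R^n}w^\beta,\qquad \G f(x)=A^{-1}\int_{\R^n}|x-y|^{2-n}f(y)\,dy .$$
Then $-\Delta\G f=c_nf$ and $w=\G(w^\beta)$. For a function $u$ near a point, taken as the origin, define
$$\mathcal P(\rho)=\int_{|x|=\rho}\Big[(x\cdot\nabla u+au)\,\partial_ru-\frac\rho2|\nabla u|^2+\frac{c_n\rho}{\beta+1}u^{\beta+1}\Big].$$
The Pohozaev identity reads
\begin{equation}\label{poh}
\mathcal P(\rho)-\mathcal P(\rho')=\int_{\rho'<|x|<\rho}(\Delta u+c_nu^\beta)(x\cdot\nabla u+au).
\end{equation}
We use three known facts.
\begin{itemize}
\item[\emph{i.}] The solutions of $-\Delta\phi=c_n\beta w^{\beta-1}\phi$ in $\R^n$ that tend to zero at infinity are spanned by $Z_0=x\cdot\nabla w+aw$ and $Z_l=\partial_lw$, $1\le l\le n$; see \cite{BE}.
\item[\emph{ii.}] A nonnegative solution of \eqref{main} in $\R^n\setminus\{0\}$ with $\mathcal P<0$ is a Delaunay solution $|x|^{-a}v(-\log|x|)$ \cite{CGS}. Here $v$ is positive and periodic, $|v'|<av$, and $\mathcal P$ determines $v$ up to translation.
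\item[\emph{iii.}] Every $u\in\M_\Sigma$ satisfies $u\le C|x-p_i|^{-a}$ in a fixed neighborhood of $p_i$, with $C$ independent of $u$ (Schoen; see \cite{P}).
\end{itemize}

Let $\sigma_1,\sigma_2$ be the reflections in the \emph{walls} $\Gamma_1=\{x_1=0\}$ and $\Gamma_2=\{x_2=0\}$. Put $\Gamma=\Gamma_1\cup\Gamma_2$ and $\iota=\sigma_1\sigma_2$. A function is \emph{even} if both reflections preserve it, and \emph{odd} if both change its sign. If $u$ is $\iota$-invariant, we write $u^\sigma=u\circ\sigma_1=u\circ\sigma_2$; then $u-u^\sigma$ is odd. The next lemma is proved in the Appendix.

\begin{lemma}\label{ends}
Let $\Sigma\subset\Gamma$ be invariant under $\sigma_1$ and $\sigma_2$. Let $u\in\M_\Sigma$ be even, with $\mathcal P<0$ at each $p_i$. Suppose $u$ is a limit of elements of $\M_\Sigma$ that are $\iota$-invariant but not even. Then $u$ has an odd Jacobi field $J\neq0$ with $J=O(|x-p_i|^{\eta-a})$ at each $p_i$, for some $\eta>0$.
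\end{lemma}

Let $\mathcal C$ be the space of $\iota$-invariant $v$ such that $v/w$ is continuous on $\Sn$, with $\|v\|=\sup|v|/w$. Let $\Theta$ be the space of even densities $\theta$, given by a continuous function on each wall, with $\|\theta\|=\sup(1+|x|)^n|\theta|<\infty$. Set
$$S\theta(x)=\int_\Gamma|x-y|^{2-n}\theta(y)\,dy .$$
On $\Sn$, the operators $\G$ and $S$ become the volume and single layer potentials of bounded densities. Hence $\G$ sends the $\iota$-invariant functions with $|f|\le w^\beta$ into a compact subset of $\mathcal C$, and $S:\Theta\to\mathcal C$ is bounded. Moreover, the part $|y|>R$ of the integral $S\theta$ has norm at most $C\|\theta\|/R$.

\begin{proposition}\label{wall}
For $n$ large there are an even $u_*\in\mathcal C$, a density $\theta_*\in\Theta$ and an odd $J_*\in\mathcal C$ such that
$$u_*=\G(u_*^\beta)+S\theta_*,\qquad J_*=\G(\beta u_*^{\beta-1}J_*).$$
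They satisfy $\inf u_*/w>0$, $\inf(1+|x|)^n\theta_*>0$, and $J_*>0$ in the quadrant $\{x_1,x_2>0\}$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{wall}.}
In this proof $x$ ranges over the unit sphere $\Sn\subset\R^{n+1}$ and $\Delta$ is its Laplacian. All volumes and areas are divided by $|\Sn|$. Constants are independent of $n$, and $o(1)$ refers to $n\to\infty$.

Put $\Omega=\{x_2>-\frac12\}$ and $Q=\Omega\cap\{x_1>0\}$. The two faces of $Q$ lie on orthogonal spheres, so a M\"obius map takes $Q$ to the quadrant. The metric $(1+\psi)^{2/a}g_{\Sn}$ has scalar curvature $n(n-1)$ when
\begin{equation}\label{sph}
(-\Delta-n)\psi=N(\psi):=a(a+1)\big[(1+\psi)^\beta-1-\beta\psi\big].
\end{equation}
For $\psi\ge-\frac12$ we have
\begin{equation}\label{N}
0\le N(\psi)\le Cn\psi^2,\qquad |N'(\psi)|\le Cn|\psi|,\qquad n\beta\psi-Cn\psi^2\le N'(\psi)\le n\beta\psi .
\end{equation}
With $\nu$ the outer normal of $Q$, the faces have positive mean curvature in this metric when
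\begin{equation}\label{mc}
\partial_\nu\psi>0\ \text{ on }\{x_1=0\},\qquad \partial_\nu\psi>\frac a{\sqrt3}(1+\psi)\ \text{ on }\partial\Omega .
\end{equation}

It suffices to find a solution $\psi\in C^1(\overline Q)$ of \eqref{sph}, with $\psi\ge-\frac12$, such that \eqref{mc} holds on the closed faces and the first Dirichlet eigenvalue of $-\Delta-n-N'(\psi)$ in $Q$ is zero. Indeed, move the metric to the quadrant, reflect its conformal factor evenly, and reflect the eigenfunction oddly. This gives $u_*$ and $J_*$. The jump of the normal derivative gives $\theta_*$, which is positive by \eqref{mc}.

\medskip\noindent\emph{Step 1: A linear estimate.}
All functions in Steps 1--3 depend only on $x'=(x_1,x_2)$ and are even in $x_1$. Let
$$\kappa=(3/4)^a,\qquad f=\kappa\big(1-\min\{x_2,0\}^2\big)^{-a}.$$
Thus $f\le1$ in $\Omega$, while $f=1$ and $\partial_\nu f=2a/\sqrt3$ on $\partial\Omega$. Let $E=f^{3/4}$ in $\Omega$ and $E=4x_2^2$ elsewhere, and set
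$$\B=E+\kappa^{3/4}n|x'|^2,\qquad \mathcal H=n\B\big(1+n\one_{\{-1/2<x_2<-1/4\}}\big).$$
The function $\B$ is bounded, and it is exponentially small in $n$ for $x_2\ge-\frac14$.

If $\int hx_2=0$, then $(-\Delta-n)\phi=h$ has a unique solution with $\partial_{x_2}\phi=0$ at $x'=0$. We claim that
\begin{equation}\label{lin0}
\sup|\phi|/\B\le C\sup|h|/\mathcal H .
\end{equation}
A computation gives $(-\Delta-n)x_i^2=(n+2)x_i^2-2$ and
\begin{equation}\label{power}
\Delta(1-x_2^2)^{-b}=\Big[2b-4b(a-b)\frac{x_2^2}{1-x_2^2}\Big](1-x_2^2)^{-b}.
\end{equation}
So, for a large constant $K$,
$$(-\Delta-n)E\ge\begin{cases}cnE,&x_2<-\frac12,\\ cn^2x_2^2E,&-\frac12<x_2<-K/\sqrt n,\\ -Cn\kappa^{3/4},&x_2>-K/\sqrt n.\end{cases}$$
In the last region $E\le C\kappa^{3/4}$. The corner of $E$ along $\partial\Omega$ contributes a positive measure. Therefore $(-\Delta-n)\B\ge c\mathcal H$ outside a set $\{|x'|\le K'/\sqrt n\}$.

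If \eqref{lin0} fails, there is a sequence $n\to\infty$ with $\sup|\phi|/\B=1$ and $\sup|h|/\mathcal H\to0$. By the maximum principle, $\phi/\B$ does not tend uniformly to zero on $\{|x'|\le K'/\sqrt n\}$. In the variable $y=\sqrt n\,x'$,
$$n^{-1}\Delta=\sum_{i,j=1}^2(\delta_{ij}-y_iy_j/n)\partial_{ij}-y\cdot\nabla .$$
So a subsequence of $\kappa^{-3/4}\phi$ converges in $C^1_{loc}(\R^2)$ to a nonzero solution of
$$\Delta_y\phi_\infty-y\cdot\nabla\phi_\infty+\phi_\infty=0,\qquad |\phi_\infty|\le e^{3y_2^2/8}+|y|^2 .$$
This function is in $L^{5/4}$ of the Gaussian measure, and it is orthogonal to all Hermite polynomials of degree different from one. Hence it is linear. Evenness and the normalization force $\phi_\infty=0$, which proves \eqref{lin0}.

\medskip\noindent\emph{Step 2: A family of solutions.}
Fix a smooth even function $g_1\ge0$, $g_1\not\equiv0$, supported in $11\le|y|\le12$. Let $g=2+\vartheta g_1$ for $0\le\vartheta\le\vartheta_1$. The number $\vartheta_1$ will be chosen independently of $n$, and constants may depend on it. Let $T$ be smooth and nondecreasing, with $T(t)=t$ for $t\le2$ and $T$ constant for $t\ge3$. We look for
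$$\psi=\psi_0+\phi-\gamma P,\qquad \psi_0=g(\sqrt n\,x_1)T(f),\qquad P=|x_1|(1+x_2)^{n/100},$$
with $\gamma\in\R$. By \eqref{power} with $b=a$, and since $\nabla x_1\cdot\nabla x_2=-x_1x_2$, we have $|(\Delta+n)\psi_0|\le Cnf$ in $\Omega$. Also
$$(\Delta+n)P=P_1+2(1+x_2)^{n/100}\delta_{\{x_1=0\}},\qquad |P_1|\le Cn^22^{n/100}.$$
On $\{x_1=0\}$, the mean of $x_2$ with weight $(1+x_2)^b$ is the Beta integral quotient $b/(b+n-1)$. For $b=n/100$ it tends to $1/101$. In particular $|\int P_1x_2|\ge1$.

The distribution of $x_2$ has density $b_n(1-x_2^2)^a$, with $b_n\asymp\sqrt n$. Put
$$\tau=\int_{\partial\Omega}\partial_\nu f=ab_n\kappa\asymp n^{3/2}\kappa .$$
We have $f\le e^{-cn(x_2+1/2)}$ for $-\frac12\le x_2\le0$, and the mean of $nx_1^2$ on each level set of $x_2$ is at most one. It follows that
\begin{equation}\label{ints}
\int_\Omega f\le C\tau/n,\qquad \int_\Omega(1+nx_1^2)\B^2\le C\tau/n^2 .
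\end{equation}

Use the norm $\sup|\phi|/\B+\kappa^{-9/10}|\gamma|$. On its unit ball $|\psi|\le C\B$, because $\kappa^{3/20}2^{n/100}$ is exponentially small. On a ball of small fixed radius also $\psi\ge-\frac12$. Given $(\phi,\gamma)$ in the latter ball, define $(\hat\phi,\hat\gamma)$ by
$$(-\Delta-n)\hat\phi=\one_\Omega\big[(\Delta+n)\psi_0+N(\psi)\big]-\hat\gamma P_1,$$
where $\hat\gamma$ makes the right side orthogonal to $x_2$. In $\Omega$ the bracket is bounded by $Cn(f+\B^2)\le C\mathcal H/n$. By \eqref{ints}, $|\hat\gamma|\le C\tau$. So \eqref{lin0} shows that $(\hat\phi,\hat\gamma)$ has norm $O(1/n)$. The difference of two brackets is at most $Cn\B^2$ times the distance of the arguments, so the Lipschitz constant is $O(1/n)$ as well.

We obtain a fixed point, continuous in $\vartheta$, and
\begin{equation}\label{dist}
(-\Delta-n)\psi=N(\psi)+2\gamma(1+x_2)^{n/100}\delta_{\{x_1=0\}}\quad\text{in }\Omega .
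\end{equation}
Here $|\phi|\le C/n$ and $|\Delta\phi|\le Cn$. Nonnegative Ricci curvature gives the dimension free bound $\|\nabla e^{t\Delta}h\|_\infty\le t^{-1/2}\|h\|_\infty$; see \cite{BGL}. Applying it to $\phi=e^{t\Delta}\phi-\int_0^te^{s\Delta}\Delta\phi\,ds$ with $t=n^{-2}$, we get $|\nabla\phi|\le C$. Hence
\begin{equation}\label{bdry}
\psi=g+O(1/n),\qquad \partial_\nu\psi=\frac{2a}{\sqrt3}\,g+O(1)\qquad\text{on }\partial\Omega .
\end{equation}
Since $g\ge2$, the second inequality in \eqref{mc} holds.

\medskip\noindent\emph{Step 3: Two integral identities.}
Let $\tau_1$ be the total mass in $\Omega$ of the last term of \eqref{dist}. On $\partial\Omega$, the law of $\sqrt n\,x_1$ converges, with its moments, to that of a centered Gaussian variable $Y$ of variance $\frac34$. Apply Green's formula on $\Omega$ to \eqref{dist}, with the test functions $x_2$ and $1-\frac n2x_1^2$. By \eqref{N} and \eqref{ints}, the term $N(\psi)$ contributes $O(\tau/n)$. The boundary terms are given by \eqref{bdry}.

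The first test function yields
$$0=\big(\tfrac1{101}+o(1)\big)\tau_1-\tfrac\tau2\,\mathbb E\,g(Y)+o(\tau).$$
Thus $\gamma>0$. As $\psi_0+\phi$ is $C^1$ and even in $x_1$, the first inequality in \eqref{mc} follows.

Since $(-\Delta-n)(1-\frac n2x_1^2)=-\frac{n(n+2)}2x_1^2$, the second yields
$$-\frac{n(n+2)}2\int_\Omega x_1^2\psi=\tau_1+\tau\,\mathbb E\big[g(Y)(1-\tfrac12Y^2)\big]+o(\tau).$$
Writing $dm=x_1^2\,dx$ and eliminating $\tau_1$, we find
\begin{equation}\label{sign0}
-n\beta\int_\Omega\psi\,dm=\frac\tau n\big(I_\vartheta+o(1)\big),\qquad I_\vartheta=\mathbb E\big[g(Y)(103-Y^2)\big].
\end{equation}
Note that $I_0>0$, and that $I_\vartheta\to-\infty$ as $\vartheta\to\infty$.

\medskip\noindent\emph{Step 4: The eigenvalue changes sign.}
Write a test function on $Q$ as $x_1\zeta$. Extend $\zeta$ evenly in $x_1$, and by zero outside $\Omega$. Twice the quadratic form of $-\Delta-n-N'(\psi)$ is
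$$\mathcal Q(\zeta)=\int_\Omega\big(|\nabla\zeta|^2-N'(\psi)\zeta^2\big)\,dm .$$
For $\zeta=\min\{1,n(x_2+\frac12)\}$ we have $\int_\Omega|\nabla\zeta|^2dm\le C_*\tau/n$, with $C_*$ independent of $\vartheta_1$. By \eqref{N} and \eqref{ints},
$$\int_\Omega N'(\psi)\zeta^2dm=n\beta\int_\Omega\psi\,dm+O(\tau/n^2).$$
Choose $\vartheta_1$ with $I_{\vartheta_1}<-C_*-1$. Then the first eigenvalue is negative at $\vartheta=\vartheta_1$.

Now let $\vartheta=0$, and let $\zeta$ be arbitrary. Write $\zeta=\bar\zeta+\zeta'$, where $\bar\zeta$ is the $m$-mean over $\Sn$, and put $\mathcal E=\int|\nabla\zeta|^2dm$. On functions odd in $x_1$, the first two eigenvalues of $-\Delta$ are $n$ and $2n+2$. Hence $(n+2)\int\zeta'^2dm\le\mathcal E$. Testing $\operatorname{div}(x_1^2\nabla x_2)=-(n+2)x_1^2x_2$ with $x_2\zeta'^2$ then gives $n^2\int x_2^2\zeta'^2dm\le C\mathcal E$. Since $|\psi|\le Cx_2^2+o(1)$, these bounds and \eqref{ints} give
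$$n\int_\Omega|\psi|\zeta'^2dm=o(1)\mathcal E,\qquad 2n\beta\Big|\bar\zeta\int_\Omega\psi\zeta'dm\Big|\le\tfrac14\mathcal E+C\bar\zeta^2\tau/n^2 .$$
By $N'(\psi)\le n\beta\psi$ and \eqref{sign0},
$$\mathcal Q(\zeta)\ge\tfrac12\mathcal E+\frac\tau n\big(I_0+o(1)\big)\bar\zeta^2 .$$
So the first eigenvalue is positive at $\vartheta=0$. By continuity it vanishes for some $\vartheta\in(0,\vartheta_1)$. \qed

\section{Construction of the half bubble towers}\label{s3}

From now on $n\ge7$ is fixed. We construct a tower at the origin, inside a small ball $B=B_\ell(0)$, over a given harmonic function $h$.

Fix $C_0>1$. Take $\lambda_0$ and a \emph{charge} $q$ such that $\lambda_0$ and $q\ell^{1-n}$ lie in $[C_0^{-1},C_0]$. Given a real sequence $r=(r_j)_{j\ge1}$ with $|r_j|\le1$, put $r_0=0$ and
$$\varepsilon=q^{1/a}/\lambda_0,\qquad \lambda_{j+1}=\varepsilon e^{r_j}\lambda_j,\qquad \rho_j=\sqrt{\lambda_j\lambda_{j+1}}\qquad(j\ge0).$$
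Thus $\lambda_1^a=q$ and $\rho_0\asymp\varepsilon^{1/2}=o(\ell)$. The other parameters are a sequence $z=(z_j)_{j\ge1}$ in $\mathbb C^n$ and a complex harmonic function $h\in C(\overline B)$, subject to
\begin{equation}\label{par}
\sup_j|z_j|\le2\delta,\qquad \sup_B|\lambda_0^ah-1|\le2\delta .
\end{equation}
Complex values are allowed so that Cauchy estimates can be used in Section \ref{s5}.

The number $\delta>0$ is small and depends only on $n$, as do the constants in $O(\delta)$ and $O(\delta^3)$. Other constants may depend on $C_0$. The symbol $o(1)$ now refers to $\ell\to0$, uniformly in $j$ and in all parameters.

With $w(y)=(1+y\cdot y)^{-a}$, the half tower is
$$W=\sum_{j\ge1}w_j,\qquad w_j(x)=\lambda_j^{-a}w(x/\lambda_j-z_j).$$
We write $w_j^0$ for $w_j$ with $z_j=0$, so that $w_j=w_j^0(1+O(\delta))$. Fix a smooth radial $\chi\ge0$, $\chi\not\equiv0$, supported in $2<|y|<3$, and let
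$$\Psi_{j,l}(x)=\lambda_j^{-a-2}(\chi Z_l)(x/\lambda_j),\qquad j\ge1,\quad 0\le l\le n .$$
Our norms are $\|\phi\|_*=\sup|\phi|/\omega$ and $\|f\|_{**}=\sup|x|^2|f|/\omega$, where
$$\omega(x)=\varepsilon^{\frac{a+1}2}|x|^{-a}\exp\Big(-(a-1)\min_{j\ge0}\big|\log(|x|/\rho_j)\big|\Big).$$
We have $\omega(y)/\omega(x)\le\max\{|x|/|y|,(|x|/|y|)^{n-3}\}$, and $\G(|x|^{-2-b})=C|x|^{-b}$ for $0<b<n-2$. Therefore
\begin{equation}\label{green}
\|\G f\|_*\le C(n)\|f\|_{**}.
\end{equation}

Let $A_0=\{|x|\ge\rho_0\}$ and $A_j=\{\rho_j\le|x|<\rho_{j-1}\}$ for $j\ge1$. In $A_j$, $j\geq1$, put $X=\max\{|x|/\lambda_j,\lambda_j/|x|\}\le C\varepsilon^{-1/2}$. There
\begin{equation}\label{zone}
|x|^aw_j^0\asymp X^{-a},\qquad |x|^a\Big(|h|+\sum_{j'\ne j}|w_{j'}|\Big)\le C\varepsilon^aX^a,\qquad |x|^a\omega\asymp\varepsilon^aX^{a-1}.
\end{equation}
In $A_0$ we have $|W|\le Cq|x|^{2-n}\le C$ and $\omega\asymp q|x|^{3-n}$.

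\begin{proposition}\label{tower}
There is $C_1$ such that, for $\ell$ small, there are a unique $\phi$ with $\|\phi\|_*\le C_1$ and unique bounded multipliers $c_{j,l}$ for which $U=W+\phi$ satisfies
\begin{equation}\label{proj}
U=\G\Big(\one_B(h+U)^\beta+\sum_{j,l}c_{j,l}\Psi_{j,l}\Big),\qquad \int\phi\,\Psi_{j,l}=0\quad\text{for all }j,l .
\end{equation}
One has $|c_{j,l}|\le C\varepsilon^a$ and
\begin{equation}\label{charge}
U(x)=q|x|^{2-n}\big(1+O(\ell)\big)\qquad\text{for }|x|\ge\ell .
\end{equation}
The solution is holomorphic in $(z,h)$, real for real data, and equivariant under $O(n)$. Each $c_{j,l}$, and $U\in C^1_{loc}(\R^n\setminus\{0\})$, depend continuously on $(q,h,r,z)$, where sequences carry the product topology.
\end{proposition}

The proof uses two lemmas. For $1\le N\le\infty$ let $V_N=\beta\sum_{1\le j\le N}\one_{A_j}(w_j^0)^{\beta-1}$.

\begin{lemma}\label{linear}
For $\ell$ small and $\|f\|_{**}<\infty$, the problem
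$$\phi=\G\Big(V_N\phi+f+\sum_{j\le N,\,l}c_{j,l}\Psi_{j,l}\Big),\qquad\int\phi\,\Psi_{j,l}=0\quad(j\le N),$$
has a unique solution with $\|\phi\|_*+\sup|c_{j,l}|<\infty$. It satisfies
$$\|\phi\|_*+\varepsilon^{-a}\sup|c_{j,l}|\le C(n)\|f\|_{**}.$$
\end{lemma}

Before proving it we estimate the error.

\begin{lemma}\label{error}
We have $\|\one_B(h+W)^\beta-\sum_jw_j^\beta\|_{**}\le C$. If $\|\phi\|_*\le C_1$ and $\ell$ is small, then
\begin{equation}\label{size}
h+W+\phi=\Big(\lambda_0^{-a}+\sum_jw_j^0\Big)\big(1+O(\delta)\big)\quad\text{in }B,
\end{equation}
and $|x|^2\big|\beta\one_B(h+W+\phi)^{\beta-1}-V_\infty\big|=O(\delta)$.
\end{lemma}

\begin{proof}
By \eqref{zone}, the error is at most $C|x|^{-a-2}\varepsilon^aX^{a-2}$ in $A_j$, $j\ge1$. In $A_0\cap B$ it is at most $C\le Cq|x|^{1-n}$. Outside $B$ it is at most $Cq\lambda_1^2|x|^{-n-2}$. Each bound is $O(|x|^{-2}\omega)$.

Next, $\omega\le C\varepsilon^{1/2}(\lambda_0^{-a}+\sum w_j^0)$ in $B$, which gives \eqref{size}. The last quantity in the lemma is $O(\delta)+C\varepsilon^aX^{2a-2}=O(\delta)+O(\varepsilon)$ in $A_j$, $j\ge1$, and it is $O(\ell^2)$ in $A_0$.
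\end{proof}

\noindent{\bf Proof of Lemma \ref{linear}.}
Suppose the estimate fails. Then there is a sequence of problems with $\varepsilon\to0$, $\|f\|_{**}\to0$ and $\|\phi\|_*+\varepsilon^{-a}\sup|c_{j,l}|=1$. Choose any index $j\le N$ in each of them. Along a subsequence, $\varepsilon^{-a}c_{j,l}\to\bar c_l$, and $\varepsilon^{-a}\lambda_j^a\phi(\lambda_jy)$ converges locally uniformly in $\R^n\setminus\{0\}$ to a solution of
$$-\Delta\bar\phi=c_n\Big(\beta w^{\beta-1}\bar\phi+\sum_l\bar c_l\chi Z_l\Big),\qquad|\bar\phi|\le C(|y|^{3-n}+|y|^{-1}).$$
The singularity at the origin is removable. Testing with $Z_l$ gives $\bar c_l=0$. Fact \emph{i} and the orthogonality conditions then give $\bar\phi=0$.

As the indices were arbitrary, $\varepsilon^{-a}\sup|c_{j,l}|\to0$, and $\phi/\omega\to0$ uniformly on the parts of the $A_j$, $1\le j\le N$, where $X$ is bounded. Since $|x|^2V_N\le CX^{-2}$, we get $\|V_N\phi\|_{**}\to0$. By \eqref{green}, $\|\phi\|_*\to0$, a contradiction.

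For finite $N$ the operator $\phi\mapsto\G(V_N\phi)$ is compact, so existence follows from the Fredholm alternative. The case $N=\infty$ follows by taking a locally uniform limit. \qed

\medskip\noindent{\bf Proof of Proposition \ref{tower}.}
Since $w_j=\G(w_j^\beta)$, problem \eqref{proj} is that of Lemma \ref{linear} with $N=\infty$ and
$$f=\one_B(h+W+\phi)^\beta-\sum_jw_j^\beta-V_\infty\phi .$$
By Lemma \ref{error}, the map $\phi\mapsto f$ is bounded at $\phi=0$ and has Lipschitz constant $O(\delta)$. The contraction principle gives existence, uniqueness and the bound on $c_{j,l}$. By \eqref{size} the iterates are holomorphic in $(z,h)$, and so is their limit. Reality and equivariance follow from uniqueness. Continuity follows from uniqueness, local elliptic estimates and dominated convergence.

For \eqref{charge}, note that $|\Delta\phi|\le C|x|^{-2}\omega$ in $B$. This bound has integral $O(q\ell)$ over $B$, and it is $O(q\ell^{1-n})$ for $|x|\ge\ell/2$. Outside $B$ we have $|\Delta\phi|\le Cq\lambda_1^2|x|^{-n-2}$. Hence $|\phi|\le C\ell q|x|^{2-n}$ for $|x|\ge\ell$. In the same region $W=q|x|^{2-n}(1+O(\lambda_1/\ell))$, and $\lambda_1\le\ell^2$. \qed

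\section{Estimates on the multipliers $c_{j,l}$}\label{s4}

Let $u=h+U$ in $B$ and $Y_{j,l}=\lambda_j\partial_lw_j$. For $j\ge1$ define $\mathcal T_j\in\mathbb C^n$ and, for real data, $\mathcal R_j\in\R$ by
$$\mathcal T_{j,l}=-\frac{e^{-ar_j}}{2aA\varepsilon^a}\sum_{l'=0}^nc_{j,l'}\int\Psi_{j,l'}Y_{j,l},\qquad \mathcal R_j=\frac1a\log\frac{\mathcal P(\rho_j)}{\mathcal P(\rho_0)} .$$
To leading order, $\mathcal R=0$ is the summed form of the Toda system $(\lambda_{j+1}/\lambda_j)^a=(\lambda_j/\lambda_{j-1})^a$. In this form the errors do not accumulate along the tower.

\begin{lemma}\label{toda}
We have $\mathcal T_j=z_j+O(\delta^3)+o(1)$. For real data, $\mathcal P(\rho_j)<0$ for all $j\ge0$, and $\mathcal R_j=r_j+O(\delta)$.
\end{lemma}

\begin{proof}
Pair the equation for $\phi$ with $\beta w_j^{\beta-1}Y_{j,l}$, and use $Y_{j,l}=\G(\beta w_j^{\beta-1}Y_{j,l})$. This gives
$$-\sum_{j',l'}c_{j',l'}\int\Psi_{j',l'}Y_{j,l}=\int HY_{j,l},\qquad H=\one_Bu^\beta-\sum_{j'}w_{j'}^\beta-\beta w_j^{\beta-1}\phi .$$
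Since $|Y_{j,l}|\le Cw_j^0$, the terms on the left with $j'\ne j$ add up to $O(\varepsilon^{2a})$. Everywhere $|H|\le C|x|^{-2}\omega\le C\varepsilon^{(a+1)/2}|x|^{-a-2}$. So the complement of $A_j$ contributes $O(\varepsilon^{a+1/2})$ on the right.

In $A_j$, put $R_j=h+\sum_{j'\ne j}w_{j'}$. By Taylor's formula and \eqref{zone},
$$\big|(H-\beta w_j^{\beta-1}R_j)Y_{j,l}\big|\le C|x|^{-n}\big(\varepsilon^{2a}X^{2a-2}+\varepsilon^{a+2}X^2\big),$$
which has integral $O(\varepsilon^{a+1})$. The remaining integrand $\beta w_j^{\beta-1}R_jY_{j,l}$ is bounded by $C\varepsilon^a|x|^{-n}X^{-2}$. Locally uniformly in $y\ne0$,
$$\varepsilon^{-a}\lambda_j^aR_j(\lambda_jy)=\text{const}+e^{ar_j}|y|^{2-n}+o(1).$$
The constant is bounded, and its contribution integrates to zero. Therefore
$$\varepsilon^{-a}\int HY_{j,l}=e^{ar_j}\int\partial_l(w^\beta)(y-z_j)|y|^{2-n}dy+o(1)=Ae^{ar_j}\partial_lw(-z_j)+o(1).$$
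Thus $\mathcal T_j=z_j(1+z_j\cdot z_j)^{-a-1}+o(1)$.

Next, by \eqref{zone} and interior estimates,
$$\lambda_j^au(\rho_jy)=d_j+|y|^{2-n}+o(1)\quad\text{in $C^1$ near }|y|=1 .$$
Here $d_0=\lambda_0^ah(0)$ and $d_j=w(z_j)$ for $j\ge1$, so $d_j=1+O(\delta)$. Substitution gives
$$\mathcal P(\rho_j)=-2a^2|\mathbb S^{n-1}|\,\varepsilon^ae^{ar_j}\big(d_j+o(1)\big),$$
and the other claims follow.
\end{proof}

\begin{lemma}\label{vanish}
If the data are real and $\mathcal R_j=0$, $\mathcal T_j=0$ for all $j$, then all $c_{j,l}$ vanish.
\end{lemma}

\begin{proof}
The function $\sum_lc_{j,l}\Psi_{j,l}$ is orthogonal to $Y_{j,1},\dots,Y_{j,n}$. By \eqref{poh} on $A_j$, it is also orthogonal to $x\cdot\nabla u+au$. After rescaling by $\lambda_j$, these functions are $O(\delta)$-close to $Z_1,\dots,Z_n,Z_0$ on the support of $\chi$. The matrix $\int\chi Z_lZ_{l'}$ is invertible, so $c_{j,l}=0$.
\end{proof}

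\section{Variation of a tower under odd perturbations}\label{s5}

The next lemma says that a tower hardly affects a perturbation which is odd about a hyperplane through its center.

\begin{lemma}\label{odd}
Suppose the data are real, satisfy \eqref{par} with $\delta$ in place of $2\delta$, and solve $\mathcal R=0$, $\mathcal T=0$. Let $\sigma$ be the reflection in a hyperplane through the origin, and let
$$V=\beta\int_0^1\big(tu+(1-t)u\circ\sigma\big)^{\beta-1}dt .$$
Assume one of the following:
\begin{itemize}
\item[(a)] $J=u-u\circ\sigma$;
\item[(b)] $u=u\circ\sigma$, and $J\in C(\overline B\setminus\{0\})$ satisfies $-\Delta J=c_nVJ$, $J\circ\sigma=-J$ and $\sup|x|^a|J|<\infty$.
\end{itemize}
Then
$$|\G(\one_BVJ)(x)|\le C\ell\,q|x|^{2-n}\sup_{\partial B}|J|\qquad\text{for }|x|\ge\ell .$$
\end{lemma}

\begin{proof}
Put $\dot U=\G(\one_BVJ)$ and $\dot h=J-\dot U$. Both are $O(|x|^{-a})$, and $\dot h$ is harmonic in $B\setminus\{0\}$, hence in $B$. It suffices to show that
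\begin{equation}\label{goal}
|\dot U(x)|\le C\ell q|x|^{2-n}\|\dot h\|_\infty\qquad\text{for }|x|\ge\ell .
\end{equation}
Indeed, the maximum principle then gives $\|\dot h\|_\infty\le\sup_{\partial B}|J|+C\ell^2\|\dot h\|_\infty$.

Keep $\lambda_0$, $q$ and $r$ fixed, and measure $(z,h)$ by $\max\{\|z\|_\infty,\lambda_0^a\|h\|_\infty\}$. Lemma \ref{toda} and \eqref{charge} hold on the complex ball \eqref{par}. By the Cauchy estimates, on the concentric ball of radius $\delta$,
\begin{equation}\label{lip}
\operatorname{Lip}(\mathcal T-z)\le\tfrac12,\qquad \operatorname{Lip}U(x)\le C\ell q|x|^{2-n}\quad(|x|\ge\ell).
\end{equation}

In case (a), $\dot U=U-U\circ\sigma$ and $\dot h=h-h\circ\sigma$. The data $(\sigma z,h\circ\sigma)$ produce $U\circ\sigma$, and they also satisfy $\mathcal T=0$. The first bound in \eqref{lip} gives $\|z-\sigma z\|_\infty\le C\|\dot h\|_\infty$. The second then gives \eqref{goal}.

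In case (b), say $\sigma=\sigma_1$. The function $h=u-\G(\one_Bu^\beta)$ is $\sigma$-invariant, so $z=\sigma z$ by the previous paragraph. The matrix $\big(\int\Psi_{j,1}Y_{j',1}\big)_{j,j'}$ is uniformly diagonally dominant, and $\int\dot U\Psi_{j,1}$ is bounded in $j$. Hence there is a bounded sequence $\dot z_j$ of multiples of $e_1$ such that
$$\dot\phi=\dot U-\sum_j\dot z_j\cdot\partial_{z_j}w_j$$
is orthogonal to every $\Psi_{j,1}$. By parity it is orthogonal to the other $\Psi_{j,l}$. Also $\|\dot\phi\|_*<\infty$, because $\inf_B|x|^a\omega>0$ for fixed $\varepsilon$.

Now $\dot U=\G(\one_BV(\dot h+\dot U))$. So $\dot\phi$ solves the derivative of \eqref{proj} in the direction $(\dot z,\dot h)$, with zero multipliers. That linear problem has a unique solution, by Lemmas \ref{linear} and \ref{error}. Thus $\dot U$ is the derivative of $U$ in this direction, and the derivative of each $c_{j,l}$ is zero. As $c_{j,l}=0$, the derivative of $\mathcal T$ is zero too. Again \eqref{lip} gives $\|\dot z\|_\infty\le C\|\dot h\|_\infty$, and then \eqref{goal}.
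\end{proof}

\section{Proof of the main theorem}\label{s6}

Let $u_*,\theta_*,J_*$ be given by Proposition \ref{wall}. The operator $\mathbb Lv=v-\G(\beta u_*^{\beta-1}v)$ is Fredholm of index zero on $\mathcal C$. It is symmetric for the product $\langle v,v'\rangle=\beta\int u_*^{\beta-1}vv'$. For $Z\in\ker\mathbb L$,
\begin{equation}\label{pair}
\langle\G f,Z\rangle=\int fZ,\qquad\langle S\theta,Z\rangle=A\int_\Gamma\theta Z .
\end{equation}
Since $J_*$ is a first Dirichlet eigenfunction of the quadrant, $\ker\mathbb L=\R J_*\oplus K_0$, where $K_0$ consists of even functions. We also have $\mathbb L|J_*|=S\theta_0$, where $\theta_0\in\Theta$ is a negative multiple of $|\nabla J_*|$.

An element of $K_0$ that vanishes on $\Gamma$ is a multiple of $|J_*|$, so it is zero by the Hopf lemma. We can therefore fix a finite dimensional space $\Theta_0\subset\Theta$ which is dual to $K_0$ under $\int_\Gamma\theta Z$. Fix also an odd $\Psi_*\in C_c^\infty(\R^n\setminus\Gamma)$ with $\int\Psi_*J_*=1$. The Fredholm alternative and \eqref{pair} give the following.

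\begin{lemma}\label{outer}
For $f\in\mathcal C$ there is a unique $(\xi,\theta,F)\in\mathcal C\times\Theta_0\times\R$ with
$$\mathbb L\xi=f+S\theta+F\,\G\Psi_*,\qquad\xi\perp\ker\mathbb L .$$
It satisfies $\|\xi\|+\|\theta\|+|F|\le C\|f\|$.
\end{lemma}

We choose $s_0>0$ small, then $R$ large, and finally $k$ large. Constants in front of powers of $s_0$ and of $1/R$ will be independent of these choices.

Let $N$ be the least integer with $2(2N)^{n-1}\ge k$, and put $\ell=R/(10N)$. Divide the part of each wall in $[-R,R]^n$ into cubes of side $10\ell$, and take their centers. Delete $O(N^{n-2})$ pairs $\{p,\iota p\}$, and add the origin if $k$ is odd, so that exactly $k$ points remain. We regard the origin as a point of $\Gamma_1$. The resulting set $\Sigma$ is invariant under $\sigma_1$ and $\sigma_2$, and its points are at least $5\ell$ apart. Put $B_i=B_\ell(p_i)$ and $D=\R^n\setminus\bigcup B_i$.

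Let $|s|\le s_0$ and $0\le\alpha\le s_0^2$. The unknowns are:
\begin{itemize}
\item $\xi\in\mathcal C$ and $\theta\in\Theta_0$, of norm at most $s_0^{3/2}$;
\item real tower data $(h_i,r^i,z^i)$ at each $p_i$, equivariant under $\iota$, with $|r^i_j|\le1$, $|z^i_j|\le\delta$ and $|h_i/u_*(p_i)-1|\le\delta$.
\end{itemize}
They form a closed convex set $\mathcal K$, where sequences carry the product topology. Set
$$\bar\theta=\theta_*+s\theta_0+\theta,\qquad q_i=(10\ell)^{n-1}\bar\theta(p_i),\qquad \lambda^i_0=u_*(p_i)^{-1/a}.$$
Proposition \ref{tower} applies with $C_0$ depending on $R$, and gives a tower $U_i$ at $p_i$. Define
\begin{equation}\label{ansatz}
v=u_*+s|J_*|+\alpha J_*+\xi,\qquad u=v-S\bar\theta+\sum_iU_i .
\end{equation}

\begin{proposition}\label{family}
For each $\alpha\in[0,s_0^2]$ there is a compact connected set $\mathcal K_\alpha\subset[-s_0,s_0]\times\mathcal K$, meeting both $s=-s_0$ and $s=s_0$, on which
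\begin{equation}\label{almost}
u=\G(u^\beta+F\Psi_*)
\end{equation}
for a continuous real function $F$. Where $F=0$, we have $u\in\M_\Sigma$, and $u\asymp|x-p_i|^{-a}$ and $\mathcal P<0$ at each $p_i$.
\end{proposition}

\begin{proof}
By \eqref{charge}, the sum of the $U_i$ is approximately a Riemann sum for $S\bar\theta$. The points $p_i$ with $\ell\le|x-p_i|\le d$ contribute $O(d+\ell)$ at $x$. The deleted points would contribute $O(N^{-1/(n-1)})w(x)$. Hence, uniformly in $x$,
\begin{equation}\label{riemann}
\Big|\sum_{i:\,x\notin B_i}U_i(x)-S\bar\theta(x)\Big|\le\big(C/R+o(1)\big)w(x)\le s_0^2w(x).
\end{equation}
Also $\|\G(\one_{\R^n\setminus D}w^\beta)\|=o(1)$. Therefore
$$f=\G\big(\one_Du^\beta-u_*^\beta-\beta u_*^{\beta-1}(v-u_*)\big)$$
has norm $O(s_0^2)$. Let $(\hat\xi,\hat\theta,F)$ be given by Lemma \ref{outer} for this $f$. Let $\hat h_i$ be the harmonic function in $B_i$ with boundary values $u-U_i-\xi+\hat\xi$, and put
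$$\hat r^i=r^i-\mathcal R^i,\qquad\hat z^i=z^i-\mathcal T^i .$$
By \eqref{riemann}, $\hat h_i/u_*(p_i)=1+O(s_0)$. Together with Lemmas \ref{toda} and \ref{outer}, this shows that the new data lie in $\mathcal K$.

This map is continuous, jointly with $(s,\alpha)$. Its image is relatively compact. For $\hat\xi$ this follows from the compactness of $\G$. For $\hat h_i$ it follows because the boundary values involve $\xi$ only through $\hat\xi$, and the other towers are harmonic near $\overline B_i$.

Browder's theorem \cite{Br} says that a continuous family of self-maps of a compact convex subset of a locally convex space, parametrized by a compact interval, has a continuum of fixed points joining the two ends of the interval. Applied on the closed convex hull of the image, it gives $\mathcal K_\alpha$.

At a fixed point the multipliers of all towers vanish, by Lemma \ref{vanish}, and
\begin{equation}\label{vfix}
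v-S\bar\theta=\G(\one_Du^\beta+F\Psi_*).
\end{equation}
So $u-U_i$ is harmonic in $B_i$, and it equals $h_i$. This proves \eqref{almost}. We have $u\asymp w$ on $D$, and $u\asymp|x-p_i|^{-a}$ on $B_i$ by \eqref{size}, with constants depending on $\ell$. When $F=0$, it follows that $g_u$ is smooth at infinity and complete. The sign of $\mathcal P$ is given by Lemma \ref{toda}.
\end{proof}

It remains to compute $F$. Let $\kappa_*=\beta(\beta-1)\int u_*^{\beta-2}|J_*|^3>0$.

\begin{lemma}\label{sign}
At every fixed point of the map above,
$$F=-\alpha\big(\kappa_*s+O(s_0^{3/2})\big),$$
and $u$ is even if and only if $\alpha=0$. If $\alpha=0$ and $s=s_0$, then $u$ has no nonzero odd Jacobi field with $J/u$ bounded.
\end{lemma}

\begin{proof}
We treat two cases together. In the first, $J=u-u^\sigma$ and $F'=F$. In the second, $u$ is an even element of $\M_\Sigma$, $J$ is an odd Jacobi field with $J/u$ bounded, and $F'=0$. In both cases
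$$J=\G(VJ+2F'\Psi_*),\qquad V=\beta\int_0^1\big(tu+(1-t)u^\sigma\big)^{\beta-1}dt .$$
Put $\tilde J=\G(\one_DVJ+2F'\Psi_*)$ and $M=\sup_D|J|/w$. Each $p_i$ is fixed by $\sigma_1$ or $\sigma_2$, so Lemma \ref{odd} applies in every $B_i$. Summing over $i$ gives
$$|J-\tilde J|\le o(1)Mw\quad\text{on }D,\qquad\text{hence}\quad M\le2\|\tilde J\| .$$

By \eqref{ansatz} and \eqref{riemann}, on $D$ we have
$$V=\beta u_*^{\beta-1}+s\beta(\beta-1)u_*^{\beta-2}|J_*|+O(s_0^{3/2})w^{\beta-1}.$$
Thus, in $\mathcal C$,
\begin{equation}\label{LJ}
\mathbb L\tilde J=s\beta(\beta-1)\G\big(u_*^{\beta-2}|J_*|\tilde J\big)+2F'\G\Psi_*+O(s_0^{3/2})\|\tilde J\| .
\end{equation}
Write $\tilde J=2\alpha'J_*+\xi'$ with $\xi'\perp J_*$. As $\xi'$ is odd, it is orthogonal to $\ker\mathbb L$. Lemma \ref{outer} gives $\|\xi'\|\le Cs_0\|\tilde J\|$, and so $\|\tilde J\|\le C|\alpha'|$. Pairing \eqref{LJ} with $J_*$ yields
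$$F'=-\alpha'\big(\kappa_*s+O(s_0^{3/2})\big).$$
If $\alpha'=0$, then $J=0$ on $D$, and $J\equiv0$ by unique continuation. Conversely, $J\equiv0$ implies $F'=0$, $\tilde J=0$ and $\alpha'=0$.

In the first case \eqref{vfix} shows that $\tilde J=v-v^\sigma$, so $\alpha'=\alpha$. In the second case, $F'=0$ and $s=s_0$ force $\alpha'=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm}.}
Let $\alpha>0$. By Lemma \ref{sign}, $F$ changes sign on the connected set $\mathcal K_\alpha$. We obtain $u_\alpha\in\M_\Sigma$ which is $\iota$-invariant but not even.

All the sets $\mathcal K_\alpha$ lie in one compact metric space. Along a sequence $\alpha\to0$ they converge, in the Hausdorff distance, to a continuum of fixed points with $\alpha=0$. On this continuum $F=0$ and $u$ is even. It therefore gives a connected set $\mathcal E\subset\M_\Sigma$ of even solutions. This set contains a solution $u'$ with $s=s_0$, and a limit $u''$ of the $u_\alpha$.

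By Lemma \ref{ends}, $u''$ has a Jacobi field $J\ne0$ with $J/u''=O(|x-p_i|^\eta)$. The volume form of $g_{u''}$ is comparable to $|x-p_i|^{-n}dx$ near $p_i$. So $u''$ is degenerate, which proves (a).

For (b) we use two standard facts on $\mathbb Z_2$-cohomology manifolds; see \cite[Chapters I and V]{Bo} and \cite[Section V.16]{Bre}. First, by Smith's theorem, the fixed set of an involution of such a space is locally connected, and its components are again $\mathbb Z_2$-cohomology manifolds. Second, by invariance of domain, a connected one contains no proper nonempty closed subset that is a $\mathbb Z_2$-cohomology manifold of the same dimension.

Suppose $\M_\Sigma$ is a topological manifold. Let $\mathcal N$ be the component containing $\mathcal E$ of the set of $\iota$-invariant solutions. Let $\mathcal N_0\subset\mathcal N$ be the component containing $\mathcal E$ of the set of even solutions. By Smith's theorem, applied to $\iota$ and then to $\sigma_1$, both are connected $\mathbb Z_2$-cohomology manifolds.

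By Lemmas \ref{ends} and \ref{sign}, $\mathcal N$ and $\mathcal N_0$ coincide near $u'$. So they have the same dimension, and $\mathcal N=\mathcal N_0$. But $\mathcal N$ is open among the $\iota$-invariant solutions and contains $u''$. It therefore contains some $u_\alpha$, which is not even. This contradiction proves (b). \qed

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{ends}.}
Let $u_m\to u$ be the given sequence, and let $J_m=u_m-u_m^\sigma\ne0$. Near a point $p_i$ write $x=p_i+e^{-t}\varsigma$ with $\varsigma\in\mathbb S^{n-1}$, and put $v_m=e^{-at}u_m$ and $\varphi_m=e^{-at}J_m$. Then
$$\mathcal L_m\varphi_m:=\big(-\partial_t^2-\Delta_\varsigma+a^2-c_nV_m\big)\varphi_m=0,$$
where $V_m$ lies between $\beta v_m^{\beta-1}$ and its reflection in a wall through $p_i$. By Fact \emph{iii}, $v_m$ and $\varphi_m$ are uniformly bounded. Since $\varphi_m$ is odd under this reflection, it has mean zero on each sphere $\{t\}\times\mathbb S^{n-1}$.

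The Pohozaev invariants of $u_m$ converge to that of $u$. Let $v$ be the Delaunay profile with the limiting invariant. By Fact \emph{ii}, if $m\to\infty$ and $t_m\to\infty$, a subsequence of $v_m(t_m+\cdot,\cdot)$ converges locally uniformly to a translate of $v$.

The operator $\mathcal L=-\partial_t^2+n-1+a^2-c_n\beta v^{\beta-1}$ annihilates the positive functions $f_\pm=e^{\pm t}(av\pm v')$. The first comes from translations of $\R^n$, and the second from the symmetry $t\mapsto-t$ of the equation. Their Wronskian $b$ is not zero. The function $f=\sqrt{f_+f_-}$ is periodic, and $\mathcal Lf=b^2/(4f^3)$. Hence $\mathcal L\ge4c$ on $L^2(\R)$ for some $c>0$.

On functions of mean zero, $-\Delta_\varsigma\ge n-1$. Take a partition $\sum\chi_j(t)^2=1$ with supports of bounded length and $\sum\chi_j'^2\le c$. On each support with $t$ and $m$ large, the potential $c_nV_m$ is within $c$ of a translate of $c_n\beta v^{\beta-1}$. So there is $T$ such that, for all large $m$,
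$$\int\varphi\,\mathcal L_m\varphi\ge2c\int\varphi^2$$
whenever $\varphi\in H^1$ is supported in $t\ge T$ and has zero spherical means.

Let $\eta^2=c$, and let $\zeta(t)$ be a cut-off equal to $0$ for $t\le T$ and to $1$ for $t\ge T+1$. Apply the inequality to $\varphi=\zeta e^{\eta\min\{t,2L-t\}}\varphi_m$. Using $\mathcal L_m\varphi_m=0$ and letting $L\to\infty$, we obtain
\begin{equation}\label{agmon}
\int_{t>T+1}e^{2\eta t}\varphi_m^2\le C\int_{T<t<T+1}\varphi_m^2 .
\end{equation}
We may take the same $T$ and $\eta$ at all the points $p_i$.

Normalize $J_m$ so that $J_m/w$ has $L^2$ norm one on the compact set $\Sn\setminus\bigcup_i\{|x-p_i|<e^{-T-1}\}$. This is possible by \eqref{agmon}. The same estimate and elliptic regularity show that a subsequence converges locally smoothly on $\Sn\setminus\Sigma$. The limit $J$ is a nonzero odd Jacobi field of $u$, and it satisfies \eqref{agmon}. Interior estimates on the cylinder then give $J=O(|x-p_i|^{\eta-a})$. \qed

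\end{document}
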